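\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\md}{\textrm{\upshape mod }}
\newcommand{\veps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}
\title[Goldbach Representations to Large Moduli]
{Goldbach Representations to Large Moduli and the density of zeros of Dirichlet $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Dirichlet $L$-functions to any modulus $q$ have altogether
$O((qT)^{9(1-\sigma)/4+\veps})$ zeros of real part at least $\sigma$ and height at most $T$.
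The exponent $9/4$ replaces the $7/3$ of Chen, Gupta and Li and, for $q=1$, the $30/13$ of Guth and Maynard.
With the known zero-free half-plane, this gives the expected average number of Goldbach representations
of the integers up to $x$ in every class to every modulus $q\le x^{8/9-\veps}$.
When the classes of both primes are prescribed, the range is $q\le x^{4/9-\veps}$.
We also obtain, with no hypothesis on common zeros,
an equivalence between one such average and the Generalized Riemann Hypothesis modulo $q$.
\end{abstract}

\maketitle

\section{Introduction and Results}\label{Intro}
No asymptotic formula is known for the weighted number of Goldbach representations
\[
G(n)=\sum_{\ell+m=n}\Lambda(\ell)\Lambda(m)
\]
of an individual even integer $n$. Its averages can be expressed through zeros of $L$-functions,
as in the work of Fujii \cite{Fuj} and Granville \cite{Gra}.
One way to approach an individual $n$ is therefore to average over $n\le x$ in a single class modulo $q$
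and to take $q$ as large as possible. At $q=x$ only one term would remain.
This paper is concerned with how large $q$ may be.

One may also impose the congruences on the summands.
Following R\"uppel \cite{Rup} and Suzuki \cite{Suz}, for $(ab,q)=1$ we put
\[
S(x;q,a,b)=\sum_{\substack{\ell+m\le x\\ \ell\equiv a,\ m\equiv b\,(\md q)}}\Lambda(\ell)\Lambda(m).
\]
Write $B_\chi$ for the supremum of the real parts of the zeros of $L(s,\chi)$,
and $B_q$ for the largest $B_\chi$ with $\chi\ (\md q)$.
Bhowmik, Halupczok, Matsumoto and Suzuki \cite[Theorems 1 and 3, Lemma 12]{BHMS} proved that
\begin{equation}\label{BHMS1}
S(x;q,a,b)=\frac{x^2}{2\ph(q)^2}+O(x^{1+B_q})
\end{equation}
and that
\begin{equation}\label{BHMS2}
\sum_{\substack{n\le x\\ n\equiv c\,(\md q)}}G(n)=\frac{\mathfrak S_q(c)}{2}x^2+O(x^{1+B_q}),
\qquad
\mathfrak S_q(c)=\frac1{\ph(q)}\prod_{\substack{p\mid q\\ p\nmid c}}\frac{p-2}{p-1}.
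\end{equation}
The quasi-Riemann hypothesis, recently established in \cite{OAI}, states that
\begin{equation}\label{QRH}
B_q\le 7/8\qquad\text{for all }q\ge1.
\end{equation}
It makes \eqref{BHMS1} and \eqref{BHMS2} asymptotic formulas for $q\le x^{1/16-\veps}$ and $q\le x^{1/8-\veps}$ respectively.
Combined with the density estimate of Chen, Gupta and Li \cite{CGL},
it gives the ranges $q\le x^{3/7-\veps}$ and $q\le x^{6/7-\veps}$. We enlarge both.

\begin{thm}\label{Goldbach}
Let $0<\veps<4/9$, $\delta=\veps/13$ and $x\ge2$.
\begin{enumerate}
\renewcommand{\labelenumi}{{\upshape (\arabic{enumi})}}
\item If $q\le x^{4/9-\veps}$ and $(ab,q)=1$, then
\[
S(x;q,a,b)=\frac{x^2}{2\ph(q)^2}\bigl(1+O(x^{-\delta})\bigr).
\]
\item If $q\le x^{8/9-\veps}$, then for every integer $c$
\[
\sum_{\substack{n\le x\\ n\equiv c\,(\md q)}}G(n)=\frac{\mathfrak S_q(c)}{2}x^2+O\left(\frac{x^{2-\delta}}{q}\right).
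\]
\end{enumerate}
The implicit constants depend only on $\veps$.
\end{thm}

\begin{rem}
If $(2,q)\mid c$, then $\mathfrak S_q(c)\gg1/q$, while proper prime powers contribute $O(x^{3/2}q^{-1}\log x)$ in (2).
Hence every such class contains a sum of two primes of size $O_\veps(q^{9/8+\veps})$.
For prime $q$ the exponent $7/6$ was obtained in \cite{CGL}, building on work of Jutila.
The proof of (1) also gives $\psi(x;q,a)\sim x/\ph(q)$ uniformly for $q\le x^{4/9-\veps}$ and $(a,q)=1$.
\end{rem}

Theorem \ref{Goldbach} rests on the following density estimate, which is the main result of the paper.
Let $N(\sigma,T,\chi)$ count, with multiplicity, the zeros $\beta+i\gamma$ of $L(s,\chi)$ with $\beta\ge\sigma$ and $|\gamma|\le T$.

\begin{thm}\label{Density}
For $q\ge1$, $T\ge2$, $1/2\le\sigma\le1$ and $\veps>0$, we have
\[
\sum_{\chi\,(\md q)}N(\sigma,T,\chi)\ll_\veps(qT)^{\frac94(1-\sigma)+\veps}.
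\]
\end{thm}

In place of $9/4$, Montgomery \cite[Theorem 12.1]{Mon} had $5/2$ and Huxley \cite{Hux} had $12/5$.
Guth and Maynard \cite{GM} reached $30/13$ for $q=1$, and the extension of their method in \cite{CGL} gives $7/3$ for general $q$.
The proof of Theorem \ref{Density} uses neither that method nor \eqref{QRH}.

The new ingredient is Proposition \ref{LV} in Section \ref{Large}.
It bounds the number of points at which two Dirichlet polynomials $A$ and $B$ are both large.
As in the Hal\'asz--Montgomery method, the large values of $B$ produce a dual function $f$ which is concentrated near the integers.
We detect this concentration by additive characters whose frequencies are products $kl$.
The large values of $A$ allow us to write $f$ as a sum of dilates $g(z/m)$ of a much smaller function $g$.
The substitution $z=mm'\xi$ turns $g(z/m)\overline{g(z/m')}$ into $g(m'\xi)\overline{g(m\xi)}$,
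and what remains is a bilinear exponential sum of Vinogradov's type in the variables $km$ and $lm'$.
An additive counterpart of this substitution is familiar from the generalized von Neumann inequalities (see \cite{GT}).
Sections \ref{Prelim} and \ref{Lemmas} contain the lemmas that we need, and Theorems \ref{Goldbach} and \ref{Density} are deduced in Section \ref{Proofs}.

Further, we consider the converse of \eqref{BHMS1}.
For $q=1$, an error term $O(x^{3/2+\veps})$ is equivalent to the Riemann Hypothesis (see \cite{Gra,BR,BHMS}).
For general $q$, the converse in \cite[Theorem 1 (2)]{BHMS} assumes that $\chi(a)+\chi(b)$ never vanishes.
It also assumes the Distinct Zero Conjecture, according to which different $L$-functions modulo $q$ share no non-trivial zero other than $1/2$.
When $a=1$ the conjecture can be dispensed with.

\begin{thm}\label{Converse}
Let $(b,q)=1$ and $1/2\le d<1$. If
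\begin{equation}\label{assumed}
S(x;q,1,b)=\frac{x^2}{2\ph(q)^2}+O_{q,\veps}(x^{1+d+\veps})\qquad\text{for every }\veps>0,
\end{equation}
then $B_\chi\le d$ for every $\chi\ (\md q)$ with $\chi(b)\ne-1$.
If $b$ has odd order modulo $q$, for example if $b=1$, then \eqref{assumed} is equivalent to $B_q\le d$.
\end{thm}

This is proved in Section \ref{GRH}, again without \eqref{QRH}.
The case $b=1$, $d=1/2$ is an unconditional equivalence with the Generalized Riemann Hypothesis (GRH) modulo $q$.

\begin{rem}
Under GRH the exponents $4/9$ and $8/9$ of Theorem \ref{Goldbach} become $1/2$ and $1$, and we do not reach these values.
Our argument is limited by zeros with real part near $2/3$ which are detected by a polynomial of length $(qT)^{3/8}$.
Nor do we remove the Distinct Zero Conjecture when neither $a$ nor $b$ is congruent to $1$.
\end{rem}

\section{Some preliminaries}\label{Prelim}
We write $e(\vartheta)=\exp(2\pi i\vartheta)$, and $\|\vartheta\|$ for the distance from $\vartheta$ to the nearest integer.
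In Sections \ref{Prelim}--\ref{Large} we fix $q\ge1$ and $T\ge2$ and put
\[
H=qT.
\]
There $\veps$ is an arbitrarily small positive number, which may change from line to line and on which implicit constants may depend.

We consider pairs $r=(\chi,t)$ with $\chi\ (\md q)$ and $|t|\le T$.
A set $\cW$ of such pairs is \emph{well spaced} if $|t-t'|\ge1$ whenever $(\chi,t)$ and $(\chi,t')$ are distinct members of $\cW$.
The first two lemmas are quoted from the literature.

\begin{lem}[{\cite[Chapter 7]{Mon}}]\label{MVT}
If $\cW$ is well spaced and $N\ge1$, then for any complex numbers $c_n$
\[
\sum_{(\chi,t)\in\cW}\Bigl|\sum_{n\le N}c_n\chi(n)n^{it}\Bigr|^2\ll(N+H)(\log 2N)\sum_{n\le N}|c_n|^2.
\]
\end{lem}

\begin{lem}[{\cite[Theorem 12.1]{Mon}, \cite{Hux}; see also \cite[Section 1]{CGL}}]\label{Classical}
We have
\[
\sum_{\chi\,(\md q)}N(\sigma,T,\chi)\ll
\begin{cases}
H^{3(1-\sigma)/(2-\sigma)+\veps}&(1/2\le\sigma\le3/4),\\
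H^{3(1-\sigma)/(3\sigma-1)+\veps}&(3/4\le\sigma\le1).
\end{cases}
\]
\end{lem}

Next we put the zero detection method of \cite[Chapter 12]{Mon} into the form that we use.
Let $N^*(\sigma)$ be the sum of $N(\sigma,T,\chi)$ over the primitive $\chi\ (\md q)$.

\begin{lem}\label{Detection}
Let $0<\eta<1/10$ and $2/3\le\sigma\le1$, and let $H$ be sufficiently large in terms of $\eta$.
There are a number $M$ with $H^\eta\le M\le H^{1/2}$, coefficients $|a_m|\le1$ and a well spaced set $\cW$, possibly empty, such that
\[
\Bigl|\sum_{M<m\le2M}a_m\chi(m)m^{it}\Bigr|\ge M^{\sigma-\eta}\qquad\text{for }(\chi,t)\in\cW
\]
and
\[
N^*(\sigma)\ll_\eta H^{2-2\sigma+5\eta}+H^\eta|\cW|.
\]
\end{lem}

\begin{proof}
Put $X=H^\eta$, $Y=H^{1/2-\eta}$, $Z=(\log H)^2$ and
\[
D(s,\chi)=\sum_{d\le X}\mu(d)\chi(d)d^{-s},\qquad c_n=\sum_{d\mid n,\ d\le X}\mu(d).
\]
If $q=1$, we discard the $O((\log H)^3)$ zeros with $|\gamma|\le Z$.
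Let $\rho=\beta+i\gamma$ be any other zero counted by $N^*(\sigma)$. Mellin inversion and a shift of the contour give
\begin{multline*}
e^{-1/Y}+\sum_{X<n\le YZ}c_n\chi(n)n^{-\rho}e^{-n/Y}\\
=\frac1{2\pi i}\int_{1/2-\beta-iZ}^{1/2-\beta+iZ}L(\rho+s,\chi)D(\rho+s,\chi)Y^s\Gamma(s)\,ds+O(H^{-1}).
\end{multline*}
So either the sum on the left or the first term on the right has modulus at least $1/3$.

In the second case, the trivial bound $D\ll X^{1/2}$ gives
\[
\int_{\gamma-Z}^{\gamma+Z}|L(\tfrac12+it,\chi)|\,dt\gg Y^{\sigma-1/2}X^{-1/2}.
\]
Each $L(s,\chi)$ has $O(\log H)$ zeros per unit of height in this range, and by \cite[Theorem 10.1]{Mon}
\[
\sum_{\chi\text{ primitive}}\int_{-T-Z}^{T+Z}|L(\tfrac12+it,\chi)|^4\,dt\ll H(\log H)^6.
\]
By H\"older's inequality, the number of these zeros is therefore
$\ll H^{1+\eta}X^2Y^{2-4\sigma}\le H^{2-2\sigma+5\eta}$.

In the first case, some range $M<n\le2M$ with $M=2^iX\le YZ$ contributes $\gg1/\log H$.
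In this range we expand
\[
n^{-\beta}=M^{-\beta}\sum_{j\ge0}\frac{(-\beta)^j}{j!}\Bigl(\log\frac nM\Bigr)^j.
\]
The terms with $j>\log H$ are negligible. Thus for some $j\le\log H$
\[
\Bigl|\sum_{M<n\le\min(2M,YZ)}c_ne^{-n/Y}\Bigl(\log\frac nM\Bigr)^j\chi(n)n^{-i\gamma}\Bigr|\gg\frac{M^\sigma}{\log H}.
\]
We keep the pair $(M,j)$ which occurs most often, and divide the coefficients by $M^{\eta/2}$, which is an upper bound for them.
Among the corresponding pairs $(\chi,-\gamma)$ we select a maximal well spaced set.
These choices lose a factor $O((\log H)^3)$ in the number of zeros, and the lemma follows.
\end{proof}

\section{Lemmas for the large values estimate}\label{Lemmas}
In this section $M$ is real and $K$ is an integer, with $1\le M\le H$ and $2\le K\le H$. We put
\[
L=10MK,\qquad \cN(\vartheta)=\#\{d\in\mathbb Z:\ 0\le d\le2L,\ \|d\vartheta\|\le1/L\}.
\]
Note that $\cN(\vartheta)\ge1$. We begin with two standard facts from the theory of bilinear exponential sums.

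\begin{lem}\label{Bilinear}
For real $\vartheta$ and complex $\alpha_h,\beta_{h}$, we have
\[
\Bigl|\sum_{|h|,|h'|\le L}\alpha_h\beta_{h'}e(hh'\vartheta)\Bigr|^2\ll L\,\cN(\vartheta)\sum_h|\alpha_h|^2\sum_{h'}|\beta_{h'}|^2.
\]
\end{lem}

\begin{proof}
Divide $\mathbb R/\mathbb Z$ into $2\lceil L\rceil$ equal arcs.
On subtracting the least $h'$ for which $h'\vartheta$ lies in a given arc, we see that this arc contains $h'\vartheta$ for at most $\cN(\vartheta)$ values of $h'$.
Hence the $h'$ can be split into $2\cN(\vartheta)$ classes, in each of which the points $h'\vartheta$ are $\gg1/L$ apart.
We apply the Cauchy--Schwarz inequality over the classes and the dual large sieve inequality within each class. This gives
\[
\sum_{|h|\le L}\Bigl|\sum_{h'}\beta_{h'}e(hh'\vartheta)\Bigr|^2\ll L\,\cN(\vartheta)\sum_{h'}|\beta_{h'}|^2,
\]
and the Cauchy--Schwarz inequality in $h$ finishes the proof.
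\end{proof}

\begin{lem}\label{Count}
If $\|d\vartheta\|>1/L$ for all $1\le d\le K$, then
\[
\#\{1\le d\le2L:\ \|d\vartheta\|\le1/K\}\ll M.
\]
\end{lem}

\begin{proof}
By Dirichlet's theorem there is a reduced fraction $c/j$ with $j\le L$ and $|\vartheta-c/j|\le1/(jL)$.
The hypothesis forces $j>K$.
As $d$ runs over $j$ consecutive integers, the points $d\vartheta$ lie within $1/j$ of $j$ equally spaced points of $\mathbb R/\mathbb Z$, one for each.
So $O(j/K)$ of them satisfy $\|d\vartheta\|\le1/K$.
There are $O(L/j)$ such blocks, and $L/K=10M$.
\end{proof}

To treat $\chi$ and $t$ together we work on the group
\[
\cG=(\mathbb Z/q\mathbb Z)^\times\times\mathbb R_{>0},\qquad
\int_\cG F(z)\,dz=\frac1q\sum_{u\in(\mathbb Z/q\mathbb Z)^\times}\int_0^\infty F(u,v)\,\frac{dv}v.
\]
The measure $dz$ is invariant under multiplication. For $z=(u,v)\in\cG$ and $r=(\chi,t)$ we set
\[
|z|=v,\qquad r(z)=\chi(u)v^{it},\qquad \theta(z)=\frac{v-u}q\in\mathbb R/\mathbb Z.
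\]
A positive integer $m$ coprime to $q$ is identified with $(m\bmod q,\,m)\in\cG$. Then
\begin{equation}\label{rules}
r(m)=\chi(m)m^{it},\qquad r(mz)=r(m)r(z),\qquad\theta(mz)=m\theta(z).
\end{equation}
In the rest of this section and in the next one, $m$ and $m'$ run over the integers in $(M,2M]$ which are coprime to $q$.

\begin{lem}\label{MeanSquare}
If $\cW$ is well spaced and $X>0$, then for any complex numbers $c_r$
\[
\int_{X\le|z|\le64X}\Bigl|\sum_{r\in\cW}c_r\,r(z)\Bigr|^2dz\ll\sum_{r\in\cW}|c_r|^2.
\]
\end{lem}

\begin{proof}
The sum over $u$ removes the cross terms between different characters.
For each character we are left with the mean square, over an interval of length $\log64$ in the variable $\log v$,
of an exponential sum whose frequencies are at least $1$ apart. Hilbert's inequality gives the required bound.
\end{proof}

The last lemma says that $\theta(z/m)$ is seldom close to a fraction with a given denominator. It holds for each individual $z$.

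\begin{lem}\label{Divisor}
Let $z\in\cG$ with $1/8\le|z|\le H$, and let $1\le d\le2L$ be an integer.
The number of $m$ with $\|d\theta(z/m)\|\le1/L$ is $O(H^\veps)$, and it is zero unless $\|d\theta(z)\|\le1/K$.
\end{lem}

\begin{proof}
The second assertion follows from $\theta(z)=m\theta(z/m)$ and $2M/L\le1/K$.
For the first, write $z=(u,v)$ and $z/m=(u_1,v/m)$, so that $mu_1\equiv u\ (\md q)$.
The condition on $m$ says that there is an integer $c\equiv du_1\ (\md q)$ with $|dv/m-c|\le q/L$.
The integer $\ell=cm$ then satisfies
\[
\ell\equiv du\ (\md q),\qquad|dv-\ell|\le\frac{2Mq}L\le\frac q{10}.
\]
These two conditions do not involve $m$, and at most one integer $\ell$ satisfies them.
If $\ell=0$, then $q\mid d$ and so $v\le1/10$, which has been excluded.
Thus $m$ divides a fixed non-zero integer of size $O(H^3)$, and the divisor bound applies.
\end{proof}

\section{Large values of a pair of Dirichlet polynomials}\label{Large}
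In this section we prove the estimate on which Theorem \ref{Density} depends.

\begin{prop}\label{LV}
Let $1\le M\le N\le H^2$, and for $r=(\chi,t)$ let
\[
A(r)=\sum_{M<m\le2M}a_m\chi(m)m^{it},\qquad B(r)=\sum_{N<n\le2N}b_n\chi(n)n^{it},
\]
where $|a_m|,|b_n|\le1$. Let $U,V>0$, and let $\cW$ be a well spaced set on which $|A(r)|\ge U$ and $|B(r)|\ge V$. Then
\[
|\cW|\ll H^\veps\left(\frac{N^2+H^{1/2}N^{3/2}}{V^2}+\frac{H^{3/4}M^{3/2}N^{5/4}+H^{3/2}MN^{1/2}}{U^2V^2}\right).
\]
\end{prop}

\begin{proof}
Write $R=|\cW|$. If $N>H/100$, then Lemma \ref{MVT} gives $R\ll H^\veps N^2V^{-2}$.
We may therefore suppose that $N\le H/100$. We use the notation of Section \ref{Lemmas} with
\[
K=\Bigl\lfloor\tfrac15(H/N)^{1/2}\Bigr\rfloor\ge2.
\]
The variable $n$, like $m$, is restricted to integers coprime to $q$. The argument has four steps.

\smallskip
\textit{Step 1}: The dual function.

For $|t|\le T$, the mean value of $e^{its}$ over $|s|\le1/T$ is a real number in $[1/2,1]$.
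Hence we can choose complex numbers $c_r$ with $|c_r|\le2$ such that the function
\[
f(z)=\sum_{r\in\cW}c_r\,r(z)
\]
satisfies
\[
RV\le\sum_{r\in\cW}|B(r)|=\frac T2\sum_nb_n\int_{-1/T}^{1/T}f(n\bmod q,\,ne^s)\,ds.
\]
Here $|ne^s-n|\le3N/T<q/2$. So the arcs $\{(n\bmod q,\,ne^s):|s|\le1/T\}$ are disjoint, and they lie in
\[
\cS=\{z\in\cG:\ N/2\le|z|\le4N,\ \|\theta(z)\|\le3N/H\}.
\]
The Cauchy--Schwarz inequality now gives
\begin{equation}\label{dual}
R^2V^2\ll NT\sum_n\int_{-1/T}^{1/T}|f(n\bmod q,\,ne^s)|^2ds\le NH\int_\cS|f(z)|^2dz.
\end{equation}

Fix a smooth function $w_0$ with values in $[0,1]$, equal to $1$ on $[1/2,4]$ and supported in $[1/4,8]$.
Put $w(z)=w_0(|z|/N)$. By Lemma \ref{MeanSquare},
\begin{equation}\label{f-norm}
\int_\cG w|f|^2\,dz\ll R.
\end{equation}

\smallskip
\textit{Step 2}: Division by $A$.

Define
\[
g(y)=\sum_{r\in\cW}\frac{c_r}{\overline{A(r)}}\,r(y),\qquad
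\cY=\Bigl\{y\in\cG:\ \frac N{8M}\le|y|\le\frac{8N}M\Bigr\}.
\]
By \eqref{rules} we have $\sum_m\overline{a_m}\,r(z/m)=\overline{A(r)}\,r(z)$. Together with Lemma \ref{MeanSquare}, this shows that
\begin{equation}\label{g-norm}
f(z)=\sum_m\overline{a_m}\,g(z/m),\qquad\int_\cY|g(y)|^2dy\ll\frac R{U^2}.
\end{equation}
We set apart the points
\[
\cE=\{y\in\cY:\ \|d\theta(y)\|\le1/L\text{ for some integer }1\le d\le K\}.
\]
Let $g_1$ and $g_2$ be the restrictions of $g$ to $\cE$ and to $\cY\setminus\cE$, extended by zero to $\cG$, and let
\[
f_i(z)=\sum_m\overline{a_m}\,g_i(z/m)\qquad(i=1,2).
\]
If $w(z)\ne0$, then every $z/m$ lies in $\cY$, so that $f(z)=f_1(z)+f_2(z)$.

For such $z$, Lemma \ref{Divisor} with $d=1,\dots,K$ shows that $z/m\in\cE$ for only $O(H^\veps K)$ values of $m$.
By the Cauchy--Schwarz inequality, the invariance of the measure and \eqref{g-norm}, we obtain
\begin{equation}\label{f1}
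\int_\cG w|f_1|^2\,dz\ll H^\veps K\sum_m\int_\cG|g_1(z/m)|^2dz\ll H^\veps KM\frac R{U^2}.
\end{equation}

\smallskip
\textit{Step 3}: A majorant whose frequencies factorize.

With $\lambda_k=1-|k|/K$, consider the non-negative function
\[
\Phi(\vartheta)=\frac1K\sum_{l=1}^K\Bigl|\frac1K\sum_{k=1}^Ke(kl\vartheta)\Bigr|^2
=\frac1K+\frac1{K^2}\sum_{0<|k|<K}\ \sum_{l=1}^K\lambda_k\,e(kl\vartheta).
\]
If $\|\vartheta\|\le3N/H$, then $\|kl\vartheta\|\le3/25<1/8$ for $1\le k,l\le K$, and so $\Phi(\vartheta)\ge1/2$. It follows that
\begin{equation}\label{majorant}
\int_\cS|f_2|^2\,dz\le2\int_\cG w(z)|f_2(z)|^2\Phi(\theta(z))\,dz=\frac2K\int_\cG w|f_2|^2\,dz+\frac{2\Sigma}{K^2},
\end{equation}
where
\[
\Sigma=\sum_{0<|k|<K}\ \sum_{l=1}^K\lambda_k\int_\cG w(z)|f_2(z)|^2e(kl\theta(z))\,dz.
\]
We use $|f_2|^2\le2|f|^2+2|f_1|^2$ on the right of \eqref{majorant}, and $|f|^2\le2|f_1|^2+2|f_2|^2$ on $\cS$.
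Then \eqref{f-norm} and \eqref{f1} give
\begin{equation}\label{reduction}
\int_\cS|f|^2\,dz\ll\frac RK+H^\veps KM\frac R{U^2}+\frac{|\Sigma|}{K^2}.
\end{equation}

\smallskip
\textit{Step 4}: The estimation of $\Sigma$.

We expand
\[
|f_2(z)|^2=\sum_{m,m'}\overline{a_m}\,a_{m'}\,g_2(z/m)\,\overline{g_2(z/m')}
\]
and substitute $z=mm'\xi$ in the integral belonging to the pair $(m,m')$.
Then $z/m=m'\xi$, $z/m'=m\xi$ and $\theta(z)=mm'\theta(\xi)$. Hence
\[
\Sigma=\int_\cG\sum_{k,l,m,m'}\lambda_k\,\overline{a_mg_2(m\xi)}\;a_{m'}g_2(m'\xi)\,
w_0\Bigl(\frac{mm'|\xi|}N\Bigr)\,e\bigl(km\cdot lm'\,\theta(\xi)\bigr)\,d\xi.
\]
By Fourier inversion, $w_0(v)=\int_{-\infty}^\infty\omega(\tau)v^{i\tau}d\tau$ for a fixed integrable function $\omega$.
We insert this formula. For given $\xi$ and $\tau$, the sum over $k,l,m,m'$ equals, up to a factor of modulus $1$,
\[
\sum_{h,h'}\alpha_h\beta_{h'}e(hh'\theta(\xi)),
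\]
where
\[
\alpha_h=\sum_{km=h}\lambda_k\,\overline{a_mg_2(m\xi)}\,m^{i\tau},\qquad
\beta_{h'}=\sum_{lm'=h'}a_{m'}g_2(m'\xi)\,(m')^{i\tau}.
\]
Both sequences are supported on non-zero integers of modulus at most $L$. By the divisor bound,
\[
\sum_h|\alpha_h|^2+\sum_{h'}|\beta_{h'}|^2\ll H^\veps K\sum_m|g_2(m\xi)|^2.
\]
We apply Lemma \ref{Bilinear}, use $\cN^{1/2}\le\cN$, and then substitute $y=m\xi$ for each $m$. This yields
\begin{equation}\label{Sigma}
\begin{aligned}
\Sigma&\ll H^\veps KL^{1/2}\int_\cG\cN(\theta(\xi))\sum_m|g_2(m\xi)|^2\,d\xi\\
&=H^\veps KL^{1/2}\int_{\cY\setminus\cE}|g(y)|^2\sum_m\cN(\theta(y/m))\,dy.
\end{aligned}
\end{equation}

Let $y\in\cY\setminus\cE$. Since $M\le N\le H/100$, we have $1/8\le|y|\le H$, so Lemma \ref{Divisor} applies to $y$.
Since $y\notin\cE$, Lemma \ref{Count} applies to $\theta(y)$.
Separating the term $d=0$ in the definition of $\cN$, we get
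\[
\sum_m\cN(\theta(y/m))\ll M+H^\veps\,\#\{1\le d\le2L:\ \|d\theta(y)\|\le1/K\}\ll H^\veps M.
\]
By \eqref{Sigma} and \eqref{g-norm}, it follows that $\Sigma\ll H^\veps(KM)^{3/2}RU^{-2}$.

Inserting this into \eqref{reduction} and then into \eqref{dual}, we arrive at
\[
R\ll H^\veps\,\frac{NH}{V^2}\left(\frac1K+\frac{M^{3/2}K^{-1/2}+MK}{U^2}\right).
\]
As $K\asymp(H/N)^{1/2}$, this proves the proposition.
\end{proof}

\section{Proofs of Theorems \ref{Goldbach} and \ref{Density}}\label{Proofs}
We start with the density estimate.

\begin{proof}[Proof of Theorem \ref{Density}]
Lemma \ref{Classical} gives the assertion for $\sigma\le2/3$ and for $\sigma\ge7/9$, so let $2/3\le\sigma\le7/9$.
A character has the same zeros in $\Re s>0$ as the primitive character which induces it, and $q$ has $O(q^\veps)$ divisors.
Hence it is enough to bound $N^*(\sigma)$, and we may assume that $H=qT$ is large.

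Fix a small $\eta>0$. Take $M$ and $\cW$ from Lemma \ref{Detection}, and call the polynomial appearing there $A$. We have to show that
\begin{equation}\label{goal}
|\cW|\ll_\eta H^{\frac94(1-\sigma)+O(\eta)},
\end{equation}
with an absolute constant in the exponent. Let $j$ be the integer for which $M^j\le H<M^{j+1}$, and put $P=M^{j+1}$. Then
\[
2\le j\le1/\eta,\qquad H<P\le H^{3/2},\qquad M\le P^{1/3}.
\]
The coefficients of $A^j$ and $A^{j+1}$ are $O_\eta(H^\eta)$.

If $P\le H^{9/8}$, then Lemma \ref{MVT} applied to $A^{j+1}$ gives $|\cW|\ll H^{O(\eta)}P^{2-2\sigma}$, which implies \eqref{goal}.

Suppose now that $P>H^{9/8}$. We split $A^j$ into $j$ polynomials supported on ranges $(N,2N]$, where $N=2^iM^j$ with $0\le i<j$.
One of these has modulus at least $M^{j(\sigma-\eta)}/j$ at no fewer than $|\cW|/j$ points of $\cW$.
We normalize its coefficients and call it $B$. Proposition \ref{LV} then applies with
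\[
N\asymp_\eta P/M\le H,\qquad U=M^{\sigma-\eta},\qquad V\gg_\eta H^{-2\eta}N^\sigma.
\]
It gives
\begin{multline*}
|\cW|\ll H^{O(\eta)}\bigl(N^{2-2\sigma}+H^{1/2}N^{3/2-2\sigma}\\
+H^{3/4}M^{1/4}P^{5/4-2\sigma}+H^{3/2}M^{1/2}P^{1/2-2\sigma}\bigr).
\end{multline*}
The first two terms in the bracket are $\ll H^{2-2\sigma}+H^{1/2}$.
This is acceptable, because $1/2\le\frac94(1-\sigma)$ for $\sigma\le7/9$.
Since $M\le P^{1/3}$, the last two terms are at most
\[
H^{3/4}P^{4/3-2\sigma}+H^{3/2}P^{2/3-2\sigma}.
\]
As $\sigma\ge2/3$, neither exponent of $P$ is positive, and we may replace $P$ by $H^{9/8}$.
Each term then becomes $H^{\frac94(1-\sigma)}$. This proves \eqref{goal} and the theorem.
\end{proof}

From now on $\veps$ is the fixed number in Theorem \ref{Goldbach}.
Let $\psi(u,\chi)=\sum_{n\le u}\chi(n)\Lambda(n)$, let $\delta_0(\chi)$ be $1$ for the principal character and $0$ for the others, and put
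\[
E(\chi)=\sup_{0\le u\le x}|\psi(u,\chi)-\delta_0(\chi)u|.
\]
The next lemma is the only place where \eqref{QRH} is used.
Any other fixed bound smaller than $1$ would serve as well, at the cost of a smaller $\delta$ in Theorem \ref{Goldbach}.

\begin{lem}\label{Moments}
For $k\in\{1,2\}$ and $q\le x^{4k/9-\veps}$, we have
\[
\sum_{\chi\,(\md q)}E(\chi)^k\ll_\veps x^{k-\veps/4}.
\]
\end{lem}

\begin{proof}
By \eqref{QRH} and the functional equation, all non-trivial zeros satisfy $1/8\le\beta\le7/8$.
For each character, the sum of $(1+|\gamma|)^{-1}$ over those with $|\gamma|\le x$ is $O((\log x)^2)$.
The explicit formula truncated at height $x$ (see \cite[Lemma 5]{BHMS}) therefore gives
\[
E(\chi)\ll x^{1/2}(\log x)^2+\sum_{\beta\ge1/2,\ |\gamma|\le x}\frac{x^\beta}{1+|\gamma|}.
\]
When $k=2$ we apply the Cauchy--Schwarz inequality to the last sum.
In both cases we then split $|\gamma|$ dyadically and $\beta$ into intervals of length $1/\log x$. This leads to
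\[
\sum_\chi E(\chi)^k\ll(\log x)^4\Biggl(qx^{k/2}+
\sup_{\substack{1/2\le\sigma\le7/8\\ 2\le T\le2x}}\frac{x^{k\sigma}}T\sum_\chi N(\sigma,T,\chi)\Biggr).
\]
Here $qx^{k/2}\le x^{k-\veps}$. Theorem \ref{Density} and the trivial bound $O(qT\log qT)$ show that, for any $\eta>0$,
\[
\sum_\chi N(\sigma,T,\chi)\ll_\eta x^\eta(qT)^{\min(1,\frac94(1-\sigma))}\le x^\eta\,T\,q^{\frac94(1-\sigma)}.
\]
Finally,
\[
x^{k\sigma}q^{\frac94(1-\sigma)}\le x^{k-\frac94\veps(1-\sigma)}\le x^{k-9\veps/32},
\]
and we take $\eta=\veps/64$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Goldbach}]
For $(a,q)=1$ write
\[
\Delta(u;a)=\psi(u;q,a)-\frac u{\ph(q)}=\frac1{\ph(q)}\sum_{\chi\,(\md q)}\overline{\chi(a)}\bigl(\psi(u,\chi)-\delta_0(\chi)u\bigr),
\]
and let $\Delta_a$ be the supremum of $|\Delta(u;a)|$ over $0\le u\le x$. We have
\begin{align*}
S(x;q,a,b)&=\sum_{\substack{\ell\le x\\ \ell\equiv a\,(\md q)}}\Lambda(\ell)\psi(x-\ell;q,b)\\
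&=\frac1{\ph(q)}\int_0^x\psi(u;q,a)\,du+O\bigl(\psi(x;q,a)\Delta_b\bigr).
\end{align*}
For $q\le x$, both $\psi(x;q,a)$ and $x/\ph(q)$ are $O(xq^{-1}\log x)$. Therefore
\begin{equation}\label{S-Delta}
S(x;q,a,b)=\frac{x^2}{2\ph(q)^2}+O\left(\frac{x\log x}q(\Delta_a+\Delta_b)\right).
\end{equation}
If $q\le x^{4/9-\veps}$, then Lemma \ref{Moments} with $k=1$ gives $\Delta_a,\Delta_b\ll x^{1-\veps/4}/\ph(q)$. This proves (1).

Now let $q\le x^{8/9-\veps}$. The orthogonality of characters and Lemma \ref{Moments} with $k=2$ give
\[
\sum_{\substack{a\,(\md q)\\(a,q)=1}}\Delta(u;a)^2\ll\frac{x^{2-\veps/4}}{\ph(q)}\qquad(0\le u\le x).
\]
Put $J=\lceil x^{\veps/12}\rceil$. Since $\psi(u;q,a)$ is non-decreasing in $u$,
\[
\Delta_a\le\frac x{J\ph(q)}+\Bigl(\sum_{i=1}^J\Delta(ix/J;a)^2\Bigr)^{1/2}.
\]
By the Cauchy--Schwarz inequality it follows that
\begin{equation}\label{Delta-sum}
\sum_{\substack{a\,(\md q)\\(a,q)=1}}\Delta_a\ll\frac xJ+J^{1/2}x^{1-\veps/8}\ll x^{1-\veps/12}.
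\end{equation}
The sum of $\Lambda(m)$ over $m\le x$ with $(m,q)>1$ is $O((\log x)^2)$, and so
\[
\sum_{\substack{n\le x\\ n\equiv c\,(\md q)}}G(n)=\sum_{\substack{a\,(\md q)\\(a(c-a),q)=1}}S(x;q,a,c-a)+O\left(\frac{x(\log x)^3}q\right).
\]
By the Chinese Remainder Theorem, the sum on the right has $\ph(q)^2\mathfrak S_q(c)$ terms.
Assertion (2) now follows from \eqref{S-Delta} and \eqref{Delta-sum}.
\end{proof}

\section{The connection between $S(x;q,1,b)$ and GRH}\label{GRH}
In \cite{BR} and \cite[Section 8]{BHMS} one takes the square root of the generating power series, which requires $a=b$.
We stay on the real axis and use the inequality of the arithmetic and geometric means instead.
The resulting one-sided bound suffices, by Landau's theorem and the classical positivity attached to the class $1\ (\md q)$.

\begin{proof}[Proof of Theorem \ref{Converse}]
Fix $\kappa$ with $d<\kappa<1$, and for $y>0$ put
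\[
P_a(y)=\sum_{n\equiv a\,(\md q)}\Lambda(n)e^{-n/y}.
\]
Partial summation and \eqref{assumed} give, for $y\ge1$,
\[
P_1(y)P_b(y)=\frac1y\int_0^\infty S(u;q,1,b)e^{-u/y}du=\frac{y^2}{\ph(q)^2}+O_{q,\kappa}(y^{1+\kappa}).
\]
Since $P_1+P_b\ge2\sqrt{P_1P_b}$, there is a constant $C$ such that
\[
Q(y)=P_1(y)+P_b(y)-\frac{2y}{\ph(q)}+Cy^\kappa\ge0\qquad(y\ge1).
\]
Consider $I(s)=\int_1^\infty Q(y)y^{-s-1}dy$. For $\Re s>1$ we have
\[
I(s)=-\frac{\Gamma(s)}{\ph(q)}\sum_{\chi\,(\md q)}\bigl(1+\overline{\chi(b)}\bigr)\frac{L'}L(s,\chi)
-\frac2{\ph(q)(s-1)}+\frac C{s-\kappa}-I_0(s),
\]
where $I_0(s)=\int_0^1(P_1(y)+P_b(y))y^{-s-1}dy$ is entire.
The right-hand side is meromorphic in $\Re s>\kappa$ and regular at $s=1$.
At any other point $\rho$ of this half-plane it has at most a simple pole, with residue
\begin{equation}\label{residue}
-\frac{\Gamma(\rho)}{\ph(q)}\sum_{\chi\,(\md q)}\bigl(1+\overline{\chi(b)}\bigr)m_\chi(\rho),
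\end{equation}
where $m_\chi(\rho)\ge0$ is the order of vanishing of $L(s,\chi)$ at $\rho$.

Suppose that the abscissa of convergence $\sigma_0$ of $I(s)$ exceeds $\kappa$.
As $Q\ge0$, Landau's theorem \cite[Lemma 15.1]{MV} shows that $\sigma_0$ is a singularity, and hence a simple pole.
Its residue is positive, because $I(s)\ge0$ for real $s>\sigma_0$.
But the real part of \eqref{residue} is not positive at $\rho=\sigma_0$, a contradiction.

Thus $I(s)$ is holomorphic in $\Re s>\kappa$, and the sum in \eqref{residue} vanishes there. Taking real parts, we find that
\[
\sum_{\chi\,(\md q)}\bigl(1+\Re\chi(b)\bigr)m_\chi(\rho)=0\qquad(\Re\rho>\kappa,\ \rho\ne1).
\]
All the terms are non-negative, so $m_\chi(\rho)=0$ whenever $\chi(b)\ne-1$.
Letting $\kappa\to d$ gives the first assertion.
If $b$ has odd order, then no character takes the value $-1$ at $b$, and so $B_q\le d$.
The reverse implication follows from \eqref{BHMS1}.
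\end{proof}

\end{document}
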